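# André's period conjecture and Schanuel's conjecture over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of André's generalized period conjecture for uniformizable Anderson $t$-motives over arbitrary subfields of $\mathbb C_\infty$. We deduce Schanuel's conjecture for all Drinfeld $\mathbb F_q[t]$-modules, including Denis's conjecture for the Carlitz exponential. We also deduce the analogue of Nesterenko's theorem conjectured by Bosser and Pellarin, a theorem on periods of the third kind with arbitrary parameters, and the Carlitz case of Schanuel's conjecture at every finite place. The main new tool is an $O(D\log D)$ zero estimate for solutions of Frobenius difference equations.

## 1. Introduction

Let $K=\mathbb F_q(\theta)$, let $\mathbb C_\infty$ be the completed algebraic closure of $K_\infty=\mathbb F_q((1/\theta))$, and let $\mathbb T=\mathbb C_\infty\langle t\rangle$ be the Tate algebra. The twist $f^{(j)}$ raises the coefficients of $f$ to the power $q^j$. We write $e_C$ for the Carlitz exponential and $\tilde\pi$ for its period.

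### Previous results

Papanikolas [Pa], using the Anderson–Brownawell–Papanikolas criterion [ABP], proved Grothendieck's period conjecture for $t$-motives over $\overline K$. For Drinfeld modules over $\overline K$, Chang and Papanikolas [CP] then determined the relations among periods and logarithms of algebraic points. Chen and Namoijam [CN], extending work of Chang in rank two, treated periods of the third kind. At finite places of degree one, Matsuzuki [Ma] recently obtained algebraic independence results for Carlitz multiple polylogarithms at rational points.

All these theorems require algebraic parameters. André's conjecture [An, Ch. 23] allows transcendental parameters, and classically it implies Schanuel's conjecture [Be]. Two longstanding function field problems are of this kind.

- Denis [De1] conjectured Schanuel's inequality for $e_C$. It was known when all the arguments are algebraic [Th], when all their exponentials are algebraic [Pa], and in special cases such as the arguments $1,\tilde\pi$ for $q\ge3$ [De1]. See [Pe2, §2].
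- Bosser and Pellarin [BP] conjectured an analogue of Nesterenko's theorem. They observed that it seems to require a variant of André's conjecture.

### New results

**Theorem A (André's conjecture).** *Let $K\subset L\subset\mathbb C_\infty$ be any field. Let $M$ be a uniformizable dual $t$-motive, given by $\Phi\in\mathrm{Mat}_r(L[t])$ with $\det\Phi=c(t-\theta)^d$, $c\neq0$, and by $\Psi\in\mathrm{GL}_r(\mathbb T)$ with $\Psi^{(-1)}=\Phi\Psi$. Let $\Gamma_M$ be its motivic Galois group over $\mathbb C_\infty$. Then*
$$\operatorname{trdeg}_K L(\Psi(\theta))\ \ge\ \operatorname{trdeg}_{\mathbb C_\infty(t)}\mathbb C_\infty(t)(\Psi)=\dim\Gamma_M .$$

Now let $\phi_t=\theta+\kappa_1\tau+\dots+\kappa_r\tau^r$ be any Drinfeld module of rank $r\geq 1$ over $\mathbb C_\infty$. Let $e$ be its exponential and $w_1,\dots,w_r$ a basis of its period lattice $\Lambda$. We identify endomorphisms with multipliers of $\Lambda$. Put $K_\phi=\operatorname{Frac}\operatorname{End}(\phi)\subset\mathbb C_\infty$ and $s=[K_\phi:K]$. The quasi-periodic functions are
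$$F_j(u)=\sum_{i\ge0}e(u/\theta^{i+1})^{q^j}\theta^i\qquad(j\ge1).$$

**Theorem B (Schanuel's conjecture).** *If $u_1,\dots,u_n\in\mathbb C_\infty$ are linearly independent over $K_\phi$, then*
$$\operatorname{trdeg}_K K\big(\kappa_1,\dots,\kappa_r,\ u_i,\,e(u_i),\,F_1(u_i),\dots,F_{r-1}(u_i):\ i\le n\big)\ge rn .$$
*In particular, $\operatorname{trdeg}_K K(\kappa_1,\dots,\kappa_r,u_i,e(u_i):i\le n)\ge n$.*

For the Carlitz module this is Denis's conjecture. It shows, for example, that $\tilde\pi,e_C(1),e_C(e_C(1)),\dots$ are algebraically independent. Theorem B also contains the Lindemann–Weierstrass theorem for every Drinfeld module over $\overline K$.

Let $E,g,h$ be Gekeler's normalized generators of the ring of Drinfeld quasi-modular forms, as in [BP].

**Theorem C (the Bosser–Pellarin conjecture).** *For every $z\in\mathbb C_\infty\setminus K_\infty$, at least three of the numbers $1/e_C(\tilde\pi z),\ E(z),\ g(z),\ h(z)$ are algebraically independent over $K$.*

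For $\delta_i\in\mathbb C_\infty[\tau]\tau$, the $t$-module $\begin{pmatrix}\phi_t&0\\ \delta_i&\theta+\tau\end{pmatrix}$ has periods $(w_j,\lambda_{ij})$, $1\le j\le r$. The $\lambda_{ij}$ are the periods of the third kind of [CN]. The class of $\delta_i$ lies in the right $\operatorname{End}(\phi)$-module
$$\operatorname{Ext}^1(\phi,C)=\mathbb C_\infty[\tau]\big/\{U\phi_t-(\theta+\tau)U: U\in\mathbb C_\infty[\tau]\}.$$

**Theorem D.** *Let $r\ge2$, and suppose the classes of $\delta_1,\dots,\delta_n$ are linearly independent over $\operatorname{End}(\phi)$. Let $L$ be generated over $K$ by the coefficients of $\phi_t$ and of the $\delta_i$. Then*
$$\operatorname{trdeg}_K L\big(w_j,F_l(w_j),\lambda_{ij}:\ j\le r,\ l<r,\ i\le n\big)\ge r^2/s+rn .$$

**Theorem E ($v$-adic Schanuel).** *Let $v$ be any finite place of $K$, and let $\alpha_1,\dots,\alpha_n\in\mathbb C_v$ satisfy $|\alpha_i|<1$. If the Carlitz logarithms $\log_C\alpha_i$ are linearly independent over $K$, then $\operatorname{trdeg}_K K(\alpha_i,\log_C\alpha_i:i\le n)\ge n$.*

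### Method

Suppose the numbers in question have transcendence degree $m$ and the corresponding functions of $t$ have transcendence degree $n$. For $Q=q^j$, linear algebra over $\mathbb F_q$ gives an auxiliary function of degree $D\approx Q^{(m+1)/(n+1)}$ that vanishes at $t=\theta^{1/Q}$. Once the parameters have been moved into a local field, inseparability makes this a zero of order $\gg Q$. Our zero estimate allows only $O(D\log D)$ zeros, so $m\ge n$. Neither the ABP criterion nor any Diophantine hypothesis on the parameters is used.

Several ingredients have precedents. The points $\theta^{1/Q}$ are used in [ABP]. Denis [De2] viewed such series as Mahler functions. The algebraicity of values at $t\in\overline{\mathbb F}_q$ is exploited in [AP]. Lemma 2.3 uses Rees valuations, and Lemma 4.1 is a variant of Kummer-theoretic arguments of Hardouin and of [CP]. The deduction of Theorems B–D follows the classical pattern of [An] and [Be].

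## 2. The zero estimate

Let $\mathbf C$ be the completed algebraic closure of a local field containing $\mathbb F_q$, and let $k=\overline{\mathbb F}_q\subset\mathbf C$. Put $\|\sum a_it^i\|_\varrho=\max|a_i|\varrho^i$ and $\|\cdot\|=\|\cdot\|_1$. Tuples and matrices carry the maximum norm.

A *contracting system* is an equation $\chi=b+B\chi^{(1)}$ with $B\in\mathrm{Mat}_r(\mathbf C[t])$, $b\in\mathbf C[t]^r$ and $\|B\|,\|b\|<1$. Put
$$B_j=BB^{(1)}\cdots B^{(j-1)},\qquad b_j=\sum_{i<j}B_ib^{(i)}.$$
The unique solution of norm less than $1$ is $\chi=\sum_{i\ge0}B_ib^{(i)}$. It is entire, because the $i$th term has degree $O(i)$ and norm at most $\|b\|^{q^i}$. It satisfies
$$\chi=b_j+B_j\chi^{(j)}.\tag{1}$$

**Theorem 2.1.** *Fix such a $\chi$, a point $\eta\in\mathbf C^N$ with $|\eta|<1$, and $\varrho\ge1$. There is a constant $C$ with the following property. If $D\geq2$ and $P\in\mathbb F_q[t,y_1,\dots,y_N,X_1,\dots,X_r]$ has total degree at most $D$, then $R(t)=P(t,\eta,\chi(t))$ is either identically zero or has at most $CD\log D$ zeros in $|t|\le\varrho$, counted with multiplicity.*

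### The universal system

Let $\delta\ge1$ bound the degrees of the entries of $B$ and $b$. Enlarge $\eta$ so that $\eta\neq0$ and so that the coefficients of $t^0,\dots,t^\delta$ in all these entries, including zero coefficients, occupy distinct positions in $\eta$. Replace these coefficients by the corresponding variables $y_i$, obtaining $\mathbf B$ and $\mathbf b$. With twisting defined by $y_i\mapsto y_i^q$, the same series gives $\boldsymbol\chi\in\mathbb F_q[t][[y]]^r$ satisfying (1).

Let $S=k[[y]]$, with maximal ideal $\mathfrak m$. Evaluation at $\eta$ maps $S$ into the valuation ring of $\mathbf C$. Write
$$\mathbf R=P(t,y,\boldsymbol\chi)=\sum_i a_it^i,\qquad a_i\in S.$$
We have $\boldsymbol\chi\equiv\mathbf b_j\pmod{\mathfrak m^{q^j}}$ and $\deg_t\mathbf b_j\le\delta j$. Hence
$$a_i\in\mathfrak m^{q^j}\qquad\text{whenever } j\ge1\text{ and } i>\delta Dj.\tag{2}$$
In the next two lemmas, $Q=q^J\ge D$.

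**Lemma 2.2.** *There is an integer $c=c(N,r)\geq1$ with the following property. Let $\zeta_1,\dots,\zeta_N\in\mathbb F_Q$, and let $x$ be the list of the $rN$ entries of the vectors $\boldsymbol\chi(\zeta_l)\in S^r$. Let $p_0,\dots,p_{N+1}\in S$ be polynomials over $k$ of degree at most $3Q$ in $y,x$, with $p_0\ne0$. Then $p_1/p_0,\dots,p_{N+1}/p_0$ satisfy a nonzero polynomial relation over $k$ of degree at most $Q^c$.*

*Proof.* The entries of $\boldsymbol\chi(\zeta_l)$ lie in $\mathbb F_Q[[y]]$, so those of $\boldsymbol\chi^{(J)}(\zeta_l)$ are their $Q$th powers. Each matrix $\mathbf B^{(i)}(\zeta_l)$ has algebraically independent entries, so $\Delta=\prod_l\det\mathbf B_J(\zeta_l)$ is nonzero.

The entries of $\mathbf B_J$ and $\mathbf b_J$ have degree less than $Q$ in $y$. By (1) and Cramer's rule, each $\Delta x_i^Q$ is an affine-linear form in $x$. Its coefficients, like $\Delta$, lie in $k[y]$ and have degree less than $NrQ$.

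Each use of such a relation lowers the degree in $x$. So if $p$ has degree at most $T'$ in $y,x$, then $\Delta^{T'}p$ is a combination of the $Q^{rN}$ monomials in $x$ with all exponents less than $Q$. The coefficients lie in $k[y]$ and have degree at most $NrQT'$.

Take $T'=3QT$. The monomials of degree $T$ in $p_0,\dots,p_{N+1}$ then span a $k$-space of dimension at most
$$Q^{rN}\binom{3NrQ^2T+N}{N}\le Q^{rN}(3NrQ^2)^N\binom{T+N}{N}.$$
There are $\frac{T+N+1}{N+1}\binom{T+N}{N}$ such monomials. They are therefore dependent for $T=Q^c$, if $c$ is large in terms of $N$ and $r$. ∎

Let $\mathfrak b_Q\subset S$ be the ideal generated by the $\mathbf R(\zeta)$ for $\zeta\in\mathbb F_Q$, and put $\beta_Q=\max_{\zeta\in\mathbb F_Q}|R(\zeta)|$. The next lemma is an effective Artin–Rees statement.

**Lemma 2.3.** *If $n\ge Q^c$ and $f\in\mathfrak b_Q\cap\mathfrak m^n$, then $|f(\eta)|\le|\eta|^{\,n-Q^c}\beta_Q$.*

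*Proof.* We may assume $\beta_Q\ne0$ and $|\eta_1|=|\eta|$. Choose $g=\mathbf R(\zeta_0)$, with $\zeta_0\in\mathbb F_Q$, such that $|g(\eta)|=\beta_Q$. Put
$$S'=S\big[\,y_i/y_1,\ \mathbf R(\zeta)/g:\ i\le N,\ \zeta\in\mathbb F_Q\big].$$
Evaluation at $\eta$ extends to $S[1/(y_1g)]$ and maps $S'$ into the valuation ring. It therefore suffices to show that
$$f^*=f\big/\big(g\,y_1^{\,n-Q^c}\big)$$
is integral over $S'$.

Since $S$ is excellent, the normalization $\widetilde S$ of $S'$ is finite over $S'$. We must show $\nu(f^*)\ge0$ for the valuation $\nu$ of each height one prime $\mathfrak p$ of $\widetilde S$. If $\nu(y_1)=0$, this holds because $f/g\in S'$.

Suppose $\nu(y_1)>0$. Then $\mathfrak p\cap S=\mathfrak m$. As $S$ is universally catenary, the dimension formula [Mat, Theorem 15.6] shows that the residue field of $\mathfrak p$ has transcendence degree $\operatorname{ht}\mathfrak m-\operatorname{ht}\mathfrak p=N-1$ over $k$. This field is algebraic over the field generated by the residues of the $y_i/y_1$ and the $\mathbf R(\zeta)/g$. So we can choose $N-1$ of these elements, say $u_1,\dots,u_{N-1}$, with algebraically independent residues.

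The $N+1$ elements $u_1,\dots,u_{N-1},y_1,g$ involve at most $N$ points $\zeta$. Over the common denominator $y_1g$, their numerators have degree at most $2D+1\le3Q$ in $y$ and the corresponding $\boldsymbol\chi(\zeta)$. Lemma 2.2 gives a nontrivial relation
$$\sum_{i,j\le Q^c}G_{ij}(u)\,y_1^ig^j=0 .$$
Every nonzero $G_{ij}$ has $\nu(G_{ij}(u))=0$, and two distinct nonzero terms must have the same valuation. Their exponents $j$ differ, since $\nu(y_1)>0$. It follows that $\nu(g)\le Q^c\nu(y_1)$.

Finally, $f\in\mathfrak m^n\subset y_1^nS'$ gives $\nu(f)\ge n\,\nu(y_1)$. Hence $\nu(f^*)\ge0$. ∎

### Proof of Theorem 2.1

Choose an integer $\lambda\geq1$ with $|\eta|^\lambda\varrho\le\frac12$, and put $n(i)=i^{2c}+\lambda i$. By (2), the order of $a_i$ is at least $q^{i/(\delta D)-1}$ for $i>\delta D$. So there is $C_0\ge2$, independent of $P$ and $D$, such that
$$a_i\in\mathfrak m^{n(i)}\qquad\text{for all } i\ge C_0D\log D .$$

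Let $Q\ge C_0D\log D$ be a power of $q$. Let $\mathbf R_Q\in S[t]$ be the remainder of $\mathbf R$ modulo $t^Q-t$, and let $R_Q\in\mathbf C[t]$ be its value at $\eta$. By Lagrange interpolation, the coefficients of $\mathbf R_Q$ lie in $\mathfrak b_Q$.

Reduction modulo $t^Q-t$ only moves terms $a_lt^l$ with $l\ge Q$ into degrees below $Q$. Hence the coefficient of $t^i$ in $\mathbf R-\mathbf R_Q$ lies in $\mathfrak m^{n(\max(i,Q))}$. In particular,
$$\|R-R_Q\|_\varrho\le2^{-Q}.\tag{3}$$

The coefficient of $t^i$ in $\mathbf R_{Q^2}-\mathbf R_Q$ therefore lies in $\mathfrak b_{Q^2}\cap\mathfrak m^{n(\max(i,Q))}$. By Lemma 2.3, applied with $Q^2$, its value at $\eta$ has absolute value at most $|\eta|^{\lambda\max(i,Q)}\beta_{Q^2}$. Thus
$$\|R_{Q^2}-R_Q\|_\varrho\le\tfrac12\beta_{Q^2}\le\tfrac12\|R_{Q^2}\|_\varrho .$$
The last inequality holds because $R_{Q^2}$ agrees with $R$ on $\mathbb F_{Q^2}$. In particular, $\|R_{Q^2}\|_\varrho=\|R_Q\|_\varrho$.

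Apply this to $Q,Q^2,Q^4,\dots$ and pass to the limit using (3). The ultrametric inequality gives
$$\|R-R_Q\|_\varrho\le\tfrac12\|R_Q\|_\varrho .$$
If $R\ne0$, then $R$ and $R_Q$ consequently have the same number of zeros in $|t|\le\varrho$. That number is less than $Q$. Taking the least admissible $Q$ proves the theorem with $C=qC_0$. ∎

## 3. The main inequality

We work on an arbitrary curve and at an arbitrary place, as Theorem E requires. For Theorems A–D one may take $\mathbf A=\mathbb F_q[t]$, $\xi(t)=\theta$ and $v=\infty$.

Let $X=\operatorname{Spec}\mathbf A$ be a smooth, geometrically connected affine curve over $\mathbb F_q$. In this section $K$ is a copy of its function field and $\xi:\mathbf A\hookrightarrow K$ is the generic point. Let $v$ be any place of $K$, and let $\mathbf C$ be the completed algebraic closure of $K_v$.

Choose $t\in\mathbf A$ such that $\mathbf A$ is finite over $\mathbb F_q[t]$, with basis $(e_l)$. Put $t_0=\xi(t)$ and
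$$\mathbb T_X=\mathbf A\otimes_{\mathbb F_q[t]}\mathbf C\langle t\rangle=\bigoplus_l\mathbf C\langle t\rangle e_l .$$
The maximum norm is multiplicative because $\mathbf A\otimes k$ is a domain. So $\mathbb T_X$ is a domain. Twisting acts on the coordinates. An element is *entire* if its coordinates are, and it then has a value at $\xi$.

**Theorem 3.1.** *Let $K\subset L\subset\mathbf C$ be a field. Let $B\in\mathrm{Mat}_r(\mathbf A\otimes L)$ satisfy $\det B^{(j)}(\xi)\ne0$ for all $j\ge0$. If $\psi\in\mathbb T_X^r$ and $\psi=B\psi^{(1)}$, then $\psi$ is entire and*
$$\operatorname{trdeg}_KL(\psi(\xi))\ge\operatorname{trdeg}_{\mathbf C(t)}\mathbf C(t)(\psi).$$

*Proof.* **Step 1: reduction to a contracting system.** Choose $\lambda\in K^\times$ with $\|\lambda^{q-1}B\|<1$. Then choose $p\in(\mathbf A\otimes\overline K)^r$ with $\|\psi-p\|<|\lambda|$. The vector $\chi=(\psi-p)/\lambda$ has norm less than $1$ and satisfies
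$$\chi=b+\lambda^{q-1}B\chi^{(1)},\qquad b=(Bp^{(1)}-p)/\lambda .$$
This equation forces $\|b\|<1$. Rename $\lambda^{q-1}B$ as $B$. As in §2, $\chi=\sum B_ib^{(i)}$ is entire and satisfies (1).

Let $\alpha$ be the finite list of coefficients of $B$ and $b$ in the basis $t^ie_l$. They are algebraic over $L$. Put
$$m=\operatorname{trdeg}_KK(\alpha,\chi(\xi)),\qquad n=\operatorname{trdeg}_{\mathbf C(t)}\mathbf C(t)(\chi).$$
It suffices to show that $m\ge n$.

**Step 2: moving $\alpha$ into a local field.** Choose a finite extension $K'/K_v$ and a nonzero $\pi\in K'$ with $|\alpha|\le|\pi|<1$. Replace $\alpha$ by variables $y$ in the series $\sum B_ib^{(i)}$. Its coefficients and its value at $\xi$ then lie in the Tate algebra $\mathcal A=K'\langle y/\pi\rangle$. Together with $y$, they generate a countable $K$-subalgebra $\mathcal A_0$. Let $\mathfrak p\subset\mathcal A$ be the kernel of evaluation at $\alpha$.

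By Noether normalization, the affinoid domain $\mathcal A/\mathfrak p$ is finite over a Tate subalgebra $K'\langle z_1,\dots,z_d\rangle$. Each nonzero element of the image of $\mathcal A_0$ divides a nonzero element of this subalgebra. The zero set of a nonzero series is closed and nowhere dense in $\mathcal O_{K'}^d$. By Baire's theorem, some point avoids all these countably many zero sets.

A maximal ideal of $\mathcal A/\mathfrak p$ above that point gives a tuple $\alpha'$ in a finite extension $K''/K'$, with $|\alpha'|\le|\pi|$. By construction, evaluation at $\alpha$ and evaluation at $\alpha'$ have the same kernel on $\mathcal A_0$.

Replacing $\alpha$ by $\alpha'$ therefore preserves $m$ and the conditions $\det B^{(j)}(\xi)\ne0$. It also preserves $n$. Indeed, finitely many monomials in $t,\chi$ are linearly independent over $\mathbf C$ exactly when some maximal minor of their coefficient matrix is nonzero, and these minors come from $\mathcal A_0$. So we may assume that $\alpha$ lies in the local field $K''$. The same is then true of $\chi(\xi)$ and of the coefficients of $\chi$.

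**Step 3: the auxiliary function.** Order the entries so that $\chi_1,\dots,\chi_n$ are algebraically independent over $\mathbf C(t)$. Choose $\eta_0\in K$ with $0<|\eta_0|<1$. Multiply a transcendence basis of $K(\alpha,\chi(\xi))/K$ by a large power of $\eta_0$. This gives $\eta=(\eta_0,\dots,\eta_m)$, algebraically independent over $\mathbb F_q$, with $|\eta|<1$.

For every nonzero $P\in\mathbb F_q[t,y_0,\dots,y_m,X_1,\dots,X_n]$, the function
$$R=P(t,\eta,\chi_1,\dots,\chi_n)$$
is then nonzero. The polynomials $P$ of degree at most $D$ form a space of dimension $\gg D^{m+n+2}$.

Let $V_T$ be the $\mathbb F_q$-span of the monomials of degree at most $T$ in $t_0$, the $\xi(e_l)$, $\alpha$, $\chi(\xi)$ and $\eta$. These numbers generate an $\mathbb F_q$-algebra of dimension $m+1$, so $\dim V_T\ll T^{m+1}$.

Let $Q=q^j$. All implied constants below are independent of $j$ and $D$. Put $\Delta=\det B_j(\xi)$, which is nonzero. By (1), both $\Delta$ and the entries of $\Delta\chi^{(j)}(\xi)$ lie in $V_{O(Q)}$. Thus
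$$P\longmapsto\Delta^DR^{(j)}(\xi)=\Delta^DP\big(t_0,\eta_0^Q,\dots,\eta_m^Q,\chi_1^{(j)}(\xi),\dots,\chi_n^{(j)}(\xi)\big)$$
is an $\mathbb F_q$-linear map into a space of dimension $\ll(DQ)^{m+1}$. It has a nonzero kernel for
$$D=\big\lceil C_1Q^{(m+1)/(n+1)}\big\rceil,\tag{4}$$
where $C_1\geq 2$ is a large constant. We obtain $R\ne0$ with $R^{(j)}(\xi)=0$.

**Step 4: counting zeros.** Let $\widetilde R\in K''\langle t\rangle$ be the determinant of multiplication by $R$ on $\mathbb T_X$. It is nonzero because $\mathbb T_X$ is a domain. By Cayley–Hamilton, it is $R$ times an entire element. Hence
$$\widetilde R(t_0^{1/Q})^Q=\widetilde R^{(j)}(t_0)=0 .$$

Put $\varrho=\max(1,|t_0|)$. By Weierstrass preparation, the zeros of $\widetilde R$ in $|t|\le\varrho$, with their multiplicities, are those of a polynomial over $K''$. Their number is therefore at least $[K''(t_0^{1/Q}):K'']$. This degree is $\gg Q$, since $t_0$ is a nonconstant element of a local field.

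On the other hand, the coordinates of $\chi$ in the basis $(e_l)$ solve a contracting system over $\mathbf C[t]$, because the structure constants of $\mathbf A$ lie in $\mathbb F_q[t]$. Moreover, $\widetilde R$ is a polynomial over $\mathbb F_q$ of degree $O(D)$ in $t$, $\eta$ and these coordinates. Theorem 2.1 gives
$$Q\ll D\log D .$$
Letting $Q\to\infty$ in (4) yields $m\ge n$. ∎

**Proof of Theorem A.** Apply Theorem 3.1 to the vector formed by all columns of $\Psi$, with $B$ a direct sum of copies of $\Phi^{(1)}$. The determinant condition holds because $\theta\ne\theta^{q^{j+1}}$. The equality with $\dim\Gamma_M$ is standard and is recalled in §4. ∎

Now return to $K=\mathbb F_q(\theta)$ and put $\mathcal K=\mathbb C_\infty(t)$. The Anderson–Thakur function $\omega\in\mathbb T^\times$ satisfies $\omega^{(1)}=(t-\theta)\omega$ and $\omega^{(1)}(\theta)=-\tilde\pi$.

**Corollary 3.2.** *Let $\mathbf f$ be a vector over $\mathbb T$ with $\mathbf f^{(1)}=\Theta\mathbf f+\mathbf a$, where $\Theta$ and $\mathbf a$ have entries in $L[t]$ and $\det\Theta=c(t-\theta)^d$, $c\ne0$. Then*
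$$\operatorname{trdeg}_KL\big(\tilde\pi,\mathbf f^{(1)}(\theta)\big)\ge\operatorname{trdeg}_{\mathcal K}\mathcal K(\omega,\mathbf f).$$

*Proof.* Appending the coordinate $1$ reduces us to $\mathbf a=0$. Let $\psi$ be the twist of the column $(\omega^{-1},\omega^{-d}\mathbf f)$. Then $\psi^{(-1)}=\Phi\psi$ for the polynomial matrix $\Phi=\operatorname{diag}(t-\theta,(t-\theta)^d\Theta^{-1})$. Apply Theorem 3.1 with $B=\Phi^{(1)}$. ∎

## 4. Galois groups

Let $\mathcal L/\mathcal K$ be a separable field extension. Let $f\mapsto f^{(1)}$ be an automorphism of $\mathcal L$ that maps $\mathcal K$ onto itself and whose fixed field $\mathcal F$ lies in $\mathcal K$. The main example is $\mathcal L=\operatorname{Frac}\mathbb T$, $\mathcal K=\mathbb C_\infty(t)$, $\mathcal F=\mathbb F_q(t)$.

We use the following result of [Pa, §§4.1–4.3]. Let $\Psi$ be an invertible matrix over $\mathcal L$ such that $\Psi^{(1)}\Psi^{-1}$ has entries in $\mathcal K$. Let $Z$ be its Zariski closure over $\mathcal K$ in the general linear group. Then there is a smooth closed subgroup $\Gamma$, defined over $\mathcal F$, such that
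$$Z_{\mathcal L}=\Psi\,\Gamma_{\mathcal L},\qquad\dim\Gamma=\operatorname{trdeg}_{\mathcal K}\mathcal K(\Psi).$$
We call $\Gamma$ the *group of $\Psi$*. In Theorem A it is $\Gamma_M$. For a block triangular $\Psi$, projection to any set of diagonal blocks is dominant on the varieties $Z$, hence surjective on groups.

**Lemma 4.1.** *Let $\Upsilon\in\mathrm{GL}_r(\mathcal L)$ satisfy $\Upsilon^{(1)}=\Theta\Upsilon$ with $\Theta\in\mathrm{GL}_r(\mathcal K)$. Suppose its group $H$ contains the scalars and acts irreducibly on $\mathcal F^r$. Let $\mathbf f_1,\dots,\mathbf f_n\in\mathcal L^r$ satisfy $\mathbf f_i^{(1)}-\Theta\mathbf f_i\in\mathcal K^r$.*

*If their $rn$ entries are algebraically dependent over $\mathcal K(\Upsilon)$, then there are $\varepsilon_i\in\operatorname{End}_H(\mathcal F^r)$, not all zero, and $\mathbf c\in\mathcal F^r$ such that*
$$\sum_i\Upsilon\varepsilon_i\Upsilon^{-1}\mathbf f_i+\Upsilon\mathbf c\in\mathcal K^r .$$

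*Proof.* Let $V=(\mathcal F^r)^n$, and stack the $\mathbf f_i$ into one column $\mathbf f$. Let $G\subset V\rtimes H$ be the group of $\Psi=\begin{pmatrix}\Upsilon^{\oplus n}&\mathbf f\\0&1\end{pmatrix}$. It is a group of affine maps of $V$ that surjects onto $H$.

By Grothendieck's theorem, $G$ has a maximal torus defined over $\mathcal F$. This torus has trivial scheme-theoretic intersection with $V$. It therefore maps isomorphically onto a maximal torus of $H$, which contains the scalars. So $G$ contains all dilations about some $\mathcal F$-point $x_0\in V$.

Temporarily take $x_0$ as origin. If $(x,\gamma)$ is a geometric point of $G$, conjugation by dilations gives $(\lambda x,\gamma)\in G$ for $\lambda\ne0$. Since $G$ is closed, this also holds for $\lambda=0$. Hence $G=U\rtimes H$ for an $H$-stable linear subspace $U$. This subspace is defined over $\mathcal F$, being the image of the smooth $\mathcal F$-scheme $G$ under $(x,\gamma)\mapsto x$.

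The dependence hypothesis says that $U\ne V$. As $V$ is a sum of copies of one simple module, there is a nonzero $H$-map $\varepsilon=(\varepsilon_1,\dots,\varepsilon_n):V\to\mathcal F^r$ that kills $U$.

Return to the original coordinates. View a point $z\in Z$ as an affine map with linear part $Y^{\oplus n}$. The $\mathcal K$-morphism
$$z\longmapsto Y\varepsilon\big(x_0-z^{-1}(0)\big)$$
is invariant under right multiplication by $G$. It is thus constant on $Z_{\mathcal L}=\Psi G_{\mathcal L}$, so its value lies in $\mathcal K^r$. Evaluating at $\Psi$ gives the assertion, with $\mathbf c=\varepsilon(x_0)$. ∎

### Drinfeld modules

Let $L_0=K(\kappa_1,\dots,\kappa_r)$ and write $e(u)=\sum a_ju^{q^j}$. The Anderson generating function is
$$f_u=\sum_{i\ge0}e(u/\theta^{i+1})t^i=\sum_{j\ge0}\frac{a_ju^{q^j}}{\theta^{q^j}-t}\in\mathbb T .$$
For $u\ne0$ it has infinitely many poles. Letting $\tau$ act by twisting, we have
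$$\phi_t(f_u)=tf_u+e(u),\qquad\epsilon(f_u)=f_{\epsilon u}\quad(\epsilon\in\operatorname{End}\phi),\qquad f_u^{(j)}(\theta)=F_j(u).$$
In particular, $\sum_{j=1}^r\kappa_jF_j(u)=e(u)-u$.

Let $\mathbf f_u$ be the column $(f_u,f_u^{(1)},\dots,f_u^{(r-1)})$. It satisfies $\mathbf f_u^{(1)}=\Theta\mathbf f_u+(0,\dots,0,e(u)/\kappa_r)^{\mathsf T}$, where $\Theta$ is a companion matrix with determinant $\pm(t-\theta)/\kappa_r$. Endomorphisms are defined over $\overline{L_0}$, so the identities above also give
$$\mathbf f_{\epsilon u}=M_\epsilon\mathbf f_u+\mathbf p .\tag{5}$$
Here $M_\epsilon\in\mathrm{Mat}_r(\overline{L_0}[t])$ is independent of $u$, and $M_{a(\theta)}=a(t)$ for $a\in\mathbb F_q[t]$. The vector $\mathbf p$ has entries in $\overline{L_0}[e(u)][t]$ and vanishes when $e(u)=0$.

The matrix $\Upsilon=(\mathbf f_{w_1},\dots,\mathbf f_{w_r})$ lies in $\mathrm{GL}_r(\mathbb T)$ (see [Pe1, §4.2] and [NP, §4]). Comparing difference equations gives the Legendre relation
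$$\det\Upsilon\in\overline{L_0}^{\,\times}\omega .\tag{6}$$
Thus $\tilde\pi$ is algebraic over the field generated by $L_0$, the periods and the quasi-periods.

Let $[\epsilon]$ be the matrix of $\epsilon\in K_\phi$ in the basis $(w_j)$, with $\theta$ replaced by $t$. Then $M_\epsilon\Upsilon=\Upsilon[\epsilon]$ for $\epsilon\in\operatorname{End}\phi$.

**Lemma 4.2.** *The group $H$ of $\Upsilon$ is the centralizer of $[K_\phi]$ in $\mathrm{GL}_r$. Hence it has dimension $r^2/s$, contains the scalars, acts irreducibly on $\mathcal F^r$, and has commutant $[K_\phi]$.*

*Proof.* We follow the argument given over $\overline K$ in [CP, §3]. The identity $M_\epsilon Y=Y[\epsilon]$ holds on $Z$, so $H$ lies in the centralizer.

Choose a finitely generated field $L'$ over which $\phi$ and its endomorphisms are defined, and such that $Z$ is defined over $L'(t)$. An element $\sigma\in\operatorname{Gal}(L'^{\rm sep}/L')$, acting on coefficients, sends $\Upsilon$ to $\Upsilon\gamma_\sigma$. Here $\gamma_\sigma\in\mathrm{GL}_r(\mathbb F_q[[t]])$ is its matrix on the $t$-adic Tate module. Since $\Upsilon\gamma_\sigma\in Z$, we get $\gamma_\sigma\in H$.

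Pink's theorem [Pi, Theorem 0.2] applies to any Drinfeld module of generic characteristic over a finitely generated field over which all its endomorphisms are defined. It says that the $\gamma_\sigma$ form an open subgroup of the centralizer of $\operatorname{End}\phi$ in $\mathrm{GL}_r(\mathbb F_q((t)))$. Such a subgroup is Zariski dense in the centralizer. ∎

## 5. Proofs of Theorems B–E

### Theorem B

Let $U=\sum K_\phi u_i$. By additivity and (5), the algebraic closure of the field in Theorem B depends only on $U$, and not on the chosen basis.

Adjoining a period outside $U$ increases $rn$ by $r$ and increases the transcendence degree by at most $r$. So we may assume $\Lambda\subset U$. Choose a basis of $U$ consisting of $r/s$ periods and further elements $u_1,\dots,u_{n'}$, so that $n=r/s+n'$.

Suppose the entries of $\mathbf f_{u_1},\dots,\mathbf f_{u_{n'}}$ are algebraically dependent over $\mathcal K(\Upsilon)$. Apply Lemmas 4.1 and 4.2, clear denominators, and use (5). We find that $f_u$ is rational for some $u=\sum\epsilon_iu_i+w$, where $w\in\Lambda$ and the $\epsilon_i\in\operatorname{End}\phi$ are not all zero. But then $u\ne0$, so $f_u$ has infinitely many poles. This contradiction shows that
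$$\operatorname{trdeg}_{\mathcal K}\mathcal K(\Upsilon,\mathbf f_{u_1},\dots,\mathbf f_{u_{n'}})=r^2/s+rn'=rn .\tag{7}$$
Corollary 3.2 and (6) finish the proof. ∎

### Theorem C

Put $A=\mathbb F_q[\theta]$. The lattice $\tilde\pi(Az+A)$ belongs to the Drinfeld module $\phi_t=\theta+g(z)\tau-h(z)^{q-1}\tau^2$. For this lattice, Gekeler's formula [Ge, Theorem 7.10] reads
$$F_1(\tilde\pi)=\tilde\pi E(z)/h(z).$$
Let $\mathcal N$ be the algebraic closure of the field generated over $K$ by the four numbers in Theorem C. Then $F_1(\tilde\pi),F_2(\tilde\pi)\in\tilde\pi\mathcal N$. Twisting (6) and evaluating at $\theta$ gives
$$zF_1(\tilde\pi)-F_1(\tilde\pi z)\in\mathcal N^\times.\tag{8}$$

Let $f$ be the generating function of $\tilde\pi z$ for the Carlitz module. By (7) for that module, $\begin{pmatrix}\omega&f\\0&1\end{pmatrix}$ has group $\mathbb G_a\rtimes\mathbb G_m$. Let $G$ be the group of the direct sum of this matrix and $\Upsilon$.

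Suppose $f$ is algebraic over $\mathcal K(\Upsilon)$. Then $G\to H$ has finite kernel. The group $H$ is commutative of dimension $2$ if $z$ is quadratic over $K$, and equals $\mathrm{GL}_2$ otherwise. Accordingly, $G^\circ$ is commutative or reductive. In neither case can it surject onto $\mathbb G_a\rtimes\mathbb G_m$. So $f$ is transcendental over $\mathcal K(\Upsilon)$.

By (8), the entries of $\Upsilon^{(1)}(\theta)$ lie in $\mathcal N(\tilde\pi,z)$. So does $f^{(1)}(\theta)=e_C(\tilde\pi z)-\tilde\pi z$. Corollary 3.2 gives
$$\operatorname{trdeg}_K\mathcal N(\tilde\pi,z)\ge\dim H+1 .$$
If $z$ is not quadratic, the right side is $5$, so $\operatorname{trdeg}_K\mathcal N\ge3$.

If $z$ is quadratic, the right side is $3$ and $z\in\mathcal N$. Choose a nonzero $a\in A$ with $az\in\operatorname{End}\phi$. Then (5), with $\epsilon=az$ and $u=\tilde\pi$, shows that $F_1(\tilde\pi z)\in\tilde\pi\mathcal N$. Now (8) forces $\tilde\pi\in\mathcal N$, and again $\operatorname{trdeg}_K\mathcal N\ge3$. ∎

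### Theorem D

Let $f$ now denote the row $(f_{w_1},\dots,f_{w_r})$. The map $U\mapsto U(f)$ is a bijection from $\mathbb C_\infty[\tau]$ onto the $\mathbb C_\infty[t]$-span of the rows of $\Upsilon$. It satisfies $(U\phi_t)(f)=tU(f)$.

The Anderson generating function of the period $(w_j,\lambda_{ij})$ has the form $(f_{w_j},g_{ij})$. Here $g_{ij}\in\mathbb T$, and $(t-\theta)g_{ij}$ takes the value $-\lambda_{ij}$ at $\theta$ [NP, §4.2]. The rows $\mathbf g_i=(g_{ij})_j$ satisfy
$$(t-\theta)\mathbf g_i-\mathbf g_i^{(1)}=\delta_i(f).\tag{9}$$
Thus $g_{ij}^{(1)}(\theta)$ lies in the field of Theorem D. By Corollary 3.2 and (6), it suffices to prove that the $g_{ij}$ are algebraically independent over $\mathcal K(\Upsilon)$.

Put $\Upsilon_*=\omega(\Upsilon^{-1})^{\mathsf T}$. By (6), its group is the image of $H$ under $\gamma\mapsto\det(\gamma)(\gamma^{-1})^{\mathsf T}$. Since $r\ge2$ and $H$ contains the scalars, this image is $H^{\mathsf T}$. In particular, $\mathcal K(\Upsilon)$ is algebraic over $\mathcal K(\Upsilon_*)$.

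By (9), Lemma 4.1 applies to $\Upsilon_*$ and the columns $(\mathbf g_i\Upsilon^{-1})^{\mathsf T}$. If the $g_{ij}$ are dependent, transposing its conclusion and clearing denominators gives
$$\sum_i\mathbf g_i[\epsilon_i]+\omega\mathbf c=\mathbf p\Upsilon .$$
Here the $\epsilon_i\in\operatorname{End}\phi$ are not all zero, $\mathbf c$ is a row over $\mathbb F_q[t]$, and $\mathbf p$ is a row over $\mathcal K\cap\mathbb T$. Put $\delta=\sum\delta_i\epsilon_i$. Applying $t-\theta-\tau$ yields
$$\delta(f)=\big((t-\theta)\mathbf p-\mathbf p^{(1)}\Theta\big)\Upsilon .$$
So $(t-\theta)\mathbf p-\mathbf p^{(1)}\Theta$ is a polynomial row.

Suppose $\mathbf p$ has a finite pole. All such poles have absolute value greater than $1$. A pole of least absolute value is not a pole of $\mathbf p^{(1)}$, so it must be $\theta$. Let $x$ be a pole of greatest absolute value. Then $|x^q|>|\theta|$, so $x^q$ is a pole of $\mathbf p^{(1)}\Theta$. It is not a pole of $\mathbf p$, a contradiction.

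Hence $\mathbf p$ is polynomial, and $\mathbf p\Upsilon=U(f)$ for some $U\in\mathbb C_\infty[\tau]$. Then $\delta=U\phi_t-(\theta+\tau)U$, contradicting the independence of the classes of the $\delta_i$. ∎

### Theorem E

Identify $v$ with a monic irreducible polynomial. In §3 take $X=\mathbb P^1\setminus\{v(x)=0\}$, $t=1/v(x)$, and let $\xi$ be the point $x=\theta$. Let $\zeta$ be the root of $v$ with $|\theta-\zeta|<1$. In $\mathbb T_X$ define
$$\mu=\frac{x-\theta^q}{x-\zeta^q},\qquad W=\prod_{j\ge0}\mu^{(j)},\qquad\ell_i=\sum_{j\ge0}\frac{\alpha_i^{q^j}}{(x-\theta^q)\cdots(x-\theta^{q^j})}.$$
These satisfy
$$W=\mu W^{(1)},\qquad W\ell_i=\alpha_i\mu W^{(1)}+(x-\zeta^q)^{-1}(W\ell_i)^{(1)}.$$
Theorem 3.1 applies to $(W,W\ell_1,\dots,W\ell_n)$. Its values at $\xi$ are $W(\theta)\ne0$ and the $W(\theta)\log_C\alpha_i$. So it suffices to prove that $W,\ell_1,\dots,\ell_n$ are algebraically independent over $\mathcal K=\mathbb C_v(x)$.

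The field $\mathcal L_0=\operatorname{Frac}\mathbb T_X=\mathbf A\otimes_{\mathbb F_q[t]}\operatorname{Frac}\mathbb C_v\langle t\rangle$ is separable over $\mathcal K$ and has fixed field $\mathbb F_q(x)$. Adjoin an indeterminate $\varpi$ with $\varpi^{(1)}=(x-\theta^q)\varpi$.

The fixed field of $\mathcal L=\mathcal L_0(\varpi)$ is still $\mathbb F_q(x)$. To see this, expand a fixed element in powers of $\varpi$. A nonzero coefficient $f$ of $\varpi^a$ satisfies $f=(x-\theta^q)^af^{(1)}$. Then $\|f\|=1$, and comparing degrees of the reductions in $k(x)$ gives $a=0$.

Since $\ell_i^{(1)}=(x-\theta^q)(\ell_i-\alpha_i)$, Lemma 4.1 applies with $\Upsilon=\varpi$. A dependence among the $\ell_i$ over $\mathcal K(\varpi)$ would give $\sum c_i\ell_i+c_0\varpi\in\mathcal K$, with $c_1,\dots,c_n\in\mathbb F_q[x]$ not all zero. Necessarily $c_0=0$. For every $j\ge1$, the residue of $\sum c_i\ell_i$ at $x=\theta^{q^j}$ is a nonzero multiple of
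$$\Big(\sum_ic_i(\theta)\log_C\alpha_i\Big)^{q^j}\ne0 .$$
So $\sum c_i\ell_i$ is not rational, a contradiction. The matrix $\Psi$ in the proof of Lemma 4.1 therefore has group $\mathbb G_a^n\rtimes\mathbb G_m$.

Finally, let $G\subset\mathbb G_m\times(\mathbb G_a^n\rtimes\mathbb G_m)$ be the group of $\operatorname{diag}(W,\Psi)$. It surjects onto the second factor, so its commutator subgroup is $\mathbb G_a^n$. The function $W$ has infinitely many zeros, so $W$ and $\varpi$ are algebraically independent over $\mathcal K$. Hence $G$ also surjects onto $\mathbb G_m^2$. Thus $\dim G=n+2$, and $W,\varpi,\ell_1,\dots,\ell_n$ are algebraically independent. ∎
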